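# Regression in Non-Euclidean Symmetric Norms is P-Hard to Approximate within Polynomial Factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $p\ge 2$, the $\ell_p$-regression problem $\min_{Ax=b}\|x\|_p$ in $m$ variables can be solved with $\widetilde O(m^{(p-2)/(3p-2)})$ linear system solves. We show that no method with parallelizable iterations can lower this to $m^{o(1)}$, unless every problem in P has a parallel algorithm of subpolynomial depth. Specifically, for every fixed $p\neq2$, approximating the optimum within a factor $m^{\Omega((1/2-1/p)^2)}$ is P-complete. This is a case of a dichotomy for symmetric norms: whenever the approximation guarantee of least squares is polynomially large, some polynomial approximation is P-hard. We also obtain a tight exponent. Under a standard sequentiality hypothesis, regression with a smooth loss of condition number $\kappa$ requires depth $\kappa^{1/2-o(1)}$. Thus Nesterov's acceleration is optimal even among parallel algorithms that read the whole input. All three results follow from one reduction of polynomial size, built on a new family of linear hash functions.

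## 1 Introduction

Given $A\in\mathbb Q^{d\times m}$ and $b\in\mathbb Q^d$, the $\ell_p$-regression problem asks for
$$\mathrm{OPT}=\min_{Ax=b}\|x\|_p .$$
For $p=2$ this is one linear system. For other $p$, the leading algorithms solve a sequence of linear systems, and much work has gone into shortening that sequence. Interior point methods use $\widetilde O(\sqrt m)$ systems [NN94], and Bubeck, Cohen, Lee and Li use $\widetilde O(m^{|1/2-1/p|})$ [BCLL18]. For $p\geq2$, Adil, Kyng, Peng and Sachdeva use $\widetilde O(m^{(p-2)/(3p-2)})$ [AKPS19, AKPS22]. Their iterative refinement also shows that crude solutions to a residual problem suffice for high accuracy. It is natural to hope that this progress ends at $m^{o(1)}$ systems, making $\ell_p$-regression essentially as easy as least squares.

Lower bounds for particular barriers or oracles cannot settle this question. An algorithm knows $A$. It may lift the problem, precondition it, or solve systems that look nothing like a reweighting of the input.

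The methods above do share one feature. Each iteration consists of linear algebra and coordinate-wise operations, and so has polylogarithmic parallel depth. A lower bound on depth therefore bounds the iteration count of every such method, whichever systems it solves. We prove such bounds under standard complexity assumptions.

### 1.1 Our Contributions

Recall that NC denotes computation with polynomial work and polylogarithmic depth. P-hardness is always under NC many-one reductions [GHR95]. *Approximating within a factor $G$* means distinguishing $\mathrm{OPT}\le\tau$ from $\mathrm{OPT}>G\tau$ for a given $\tau$. Throughout, $c>0$ is a sufficiently small absolute constant.

**Theorem 1.1.** *Fix $p\in[1,\infty]$ with $p\ne2$, and let $\varepsilon=|1/2-1/p|$. Approximating $\ell_p$-regression within a factor $m^{c\varepsilon^2}$ is P-complete. This holds even if $A$ and $b$ have $O(\log m)$-bit entries and $A$ has condition number at most $3$.*

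For comparison, one least squares solve gives a factor $m^{\varepsilon}$. Since our reduction has polynomial size, it excludes subpolynomial depth as well as polylogarithmic depth.

**Corollary 1.2.** *Fix $p\ne2$. If $\ell_p$-regression can be approximated within $m^{o(1)}$ with polynomial work and depth $m^{o(1)}$, then every problem in P has an algorithm with polynomial work and depth $n^{o(1)}$ on inputs of length $n$. If it can be so approximated in space $m^{o(1)}$, then every problem in P can be solved in space $n^{o(1)}$.*

The source of this hardness is the distance from Euclidean geometry. A norm on $\mathbb R^m$ is *symmetric* if it is invariant under permutations and sign changes of the coordinates. Examples include $\ell_p$, top-$k$ and Orlicz norms. Its *distortion* is
$$\Delta=\max_{\|x\|_2=1}\|x\|\Big/\min_{\|x\|_2=1}\|x\| .$$
The least squares solution is a $\Delta$-approximation to $\min_{Ax=b}\|x\|$. So if $\Delta=m^{o(1)}$, there is an $m^{o(1)}$-approximation in NC. Our second result is a converse.

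**Theorem 1.3.** *Fix a symmetric norm on $\mathbb R^m$ for each $m$, with $\|e_1\|=1$. Assume that $\|e_1+\dots+e_j\|$ can be approximated within a factor $2$ in NC, given $j$ and $m$ in unary. If $\Delta\ge m^{\varepsilon}$ for a fixed $\varepsilon\in(0,1]$ and all large $m$, then approximating $\min_{Ax=b}\|x\|$ within $m^{c\varepsilon^3}$ is P-hard.*

To bound the exponent of the depth, we need a quantitative assumption. A *reversible circuit* on $s\ge3$ wires is a sequence of $T$ gates, each of which permutes the eight settings of some three wires. Its output is the final value of the first wire.

**Hypothesis 1.4 (Sequentiality).** *For all $\sigma,\gamma>0$, no algorithm with polynomial work and depth $T^{1-\gamma}$ evaluates all reversible circuits with $T$ gates on at most $T^\sigma$ wires.*

By Bennett's simulation [Ben89], reversibility is no restriction. The hypothesis therefore follows from the iterated sequential functions used in time-lock puzzles and delay functions, such as repeated squaring [RSW96, BBBF18].

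Our third result concerns the loss
$$F_\kappa(x)=\sum_{i=1}^m\Big(x_i^2+(\kappa-1)(|x_i|-1)_+^2\Big),$$
which is $2$-strongly convex and $2\kappa$-smooth. Started at the least squares solution, accelerated gradient descent [Nes83] approximates $\min_{Ax=b}F_\kappa(x)$ within a factor $2$ in $O(\sqrt\kappa\log\kappa)$ iterations.

**Theorem 1.5.** *Assume Hypothesis 1.4, and consider algorithms with polynomial work.*

1. *For every $\gamma>0$, no algorithm of depth $\kappa^{1/2-\gamma}m^{o(1)}$ approximates $\min_{Ax=b}F_\kappa(x)$ within a factor $2$.*
2. *For fixed $p\neq2$ and $\varepsilon=|1/2-1/p|$, no algorithm of depth $m^{c\varepsilon^2}$ approximates $\ell_p$-regression within $m^{c\varepsilon^2}$.*

All of these follow from one statement. It is hard to tell whether a linear system has a flat solution, or all its solutions are large on a small set of coordinates.

**Theorem 1.6.** *For every rational $\eta\in(0,1]$ there are an integer $C$ and an NC algorithm with the following guarantee. It is given a reversible circuit with $T$ gates on $s$ wires, an input to the circuit, and an integer $N\ge s^C$ in unary. It returns a system $Ax=b$ in $m\le TN^{O(1/\eta)}$ variables such that:*

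1. *If the circuit outputs $0$, some solution has $\|x\|_\infty\le1$.*
2. *If the circuit outputs $1$, there is a set $S$ of at most $m/N$ coordinates such that every solution has $\|x_S\|_2\ge\sqrt m/\Gamma$, where $\Gamma=17\,TN^{\eta}$.*

*The matrix $A$ does not depend on the input to the circuit.*

Our results have two limits. The exponent $c\varepsilon^2$ is far below $(p-2)/(3p-2)$, so we do not determine the optimal exponent for $\ell_p$. Also, a bound on depth does not restrict algorithms that combine a few solves with long sequential computations.

### 1.2 Technical Overview

**Following a Computation with Fingerprints.** Let $z_0,\dots,z_T\in\mathbb F_2^s$ be the states of the circuit. The indicator functions of these states evolve linearly, but in dimension $2^s$. We replace the indicator of $z$ by $y\mapsto M(y+z)$, where $M(e)=\Pr_r[h_r(e)=0]$ for a family of linear hash functions $h_r$. If seeds and hash values have logarithmic length, then $M$ has polynomially many nonzero Fourier coefficients. The evolution remains linear, apart from error terms of the form $[y_i\ne z_i]\,M(y+z)$.

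**Where the Norm Enters.** We write every error term as a combination, with uniformly small coefficients, of functions from one short list. The coefficients are the regression variables. At any point $y$, few functions on the list are nonzero. A flat vector has a small inner product with a sparse vector. Hölder's inequality detects this for $p>2$, while Cauchy–Schwarz does not.

**Certified Collisions.** To build the list, we need more than a small collision probability. We split the event $h_r(e)=0$, $e\ne0$, into a few cases. In each case, many seed bits must equal a linear function of $e$ whose coefficients depend only on the *other* seed bits. We call such a hash family a *filter*.

**Composition with Retries.** A simple filter shortens its input by a factor $16$. Composing $\log s$ copies with independent seeds gives a reduction of quasi-polynomial size, since every stage must be very reliable. We instead let unreliable stages share one tape of random bits. A stage that fails tries again further along the tape, and the hash value records the result of every possible schedule of retries. Losing the input now takes many failures. A failed attempt never affects a later attempt, so the certificates of these failures combine. The number of schedules inflates the output, and a recursion with summable losses removes this inflation.

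### 1.3 Related Works

**$\ell_p$-Regression.** Besides the works above, Jambulapati, Liu and Sidford [JLS22] replace $m$ by the smaller dimension in overconstrained problems. Ene, Nguyen and Vladu [ENV25] give improved reweighted least squares methods. See [AKPS22] for a fuller history.

**Lower Bounds for Restricted Methods.** There are lower bounds for self-concordant barriers for $\ell_p$ balls [BCLL18] and for path-following methods [TY96]. There are also oracle bounds for first-order methods [NY83], for parallel convex optimization [Nem94, BJLLS19], and recently for packing and covering programs [DK26]. Theorem 1.5(1) is a conditional analogue of the $\sqrt\kappa$ bound of [NY83] in which nothing is hidden from the algorithm.

**P-Completeness.** Linear programming is P-complete [DLR79], and so is approximating its value when the inequalities must hold exactly [Ser91]. In the usual encoding, the error in a gate can double at each level. It therefore gives no useful gap for regression. Positive linear programs can be approximated in NC [LN93].

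The closest published result we know is by Kalai, Raz and Regev [KRR16]. Using no-signaling proofs [KRR14], they show that approximately maximizing over a fixed polytope is P-hard under reductions of quasi-polynomial size. We share their strategy of making a linear relaxation follow a computation without amplifying errors.

**Fingerprinting.** Following a computation through random linear fingerprints goes back to the sum-check protocol [LFKN92] and its versions for space-bounded verifiers [FL93, GKR15]. Linear hashing with logarithmic seed length is due to Naor and Naor [NN93]. What we add is the structure of the collisions.

### 1.4 Organization of Paper

Section 2 constructs filters, and Section 3 uses them to prove Theorem 1.6. Section 4 proves Theorems 1.1 and 1.3. Section 5 proves Theorem 1.5. Logarithms are base $2$, and $[\cdot]$ denotes an indicator.

## 2 Linear Hashing with Certified Collisions

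In this section, linear algebra is over $\mathbb F_2$. We fix an integer $k\ge1$, and let $a_0$ be the least power of two with $2^{a_0}\ge30k^2$. We will prove the following result, whose terms are defined next.

**Theorem 2.1.** *For every sufficiently large power of two $\lambda$, there is a filter of type*
$$\big(2^{\lambda/(8a_0)}\to\lambda;\ 18\lambda,\ \lambda/5\big).$$
*Its full description can be computed with work $2^{O(k^2\lambda)}$ and depth $\mathrm{poly}(\lambda)$.*

### 2.1 Preliminaries

**Definition 2.2 (Filter).** Let $n,n',\lambda$ be positive integers and let $\mu\ge0$. A *filter of type $(n\to n';\lambda,\mu)$* has linear maps $h_r:\mathbb F_2^{kn}\to\mathbb F_2^{kn'}$, indexed by seeds $r\in\mathbb F_2^{15k^2\lambda}$. For each input coordinate $i$, it also has a partition of $\{(r,e):e_i=1\}$ into at most $8^\lambda$ *cells*, which may be empty. Each cell is labelled *passing* or *failing*, and the following hold.

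- **(F1)** For each cell $\mathcal C$ and seed $r$, the set $\{e:(r,e)\in\mathcal C\}$ is given by at most $17k\lambda$ affine equations, which may be inconsistent.
- **(F2)** A passing cell names an output coordinate $j$ such that $h_r(e)_j=1$ throughout the cell.
- **(F3)** A failing cell names a set $P$ of at least $k\mu$ *predicted* seed positions. It also names matrices $W(r_{\bar P})$, depending only on the seed bits outside $P$, such that $r_P=W(r_{\bar P})\,e$ throughout the cell.

We call $\lambda$ the *cost* and $\mu$ the *yield*. We may always lower the yield. By padding with zeros, we may also shorten the input or lengthen the output.

A filter can be applied *blockwise*, with one seed, to $q$ blocks. This gives type $(qn\to qn';\lambda,\mu)$, where for coordinate $i$ we use the cells of the block containing $i$.

**Lemma 2.3.** *For every integer $a\ge a_0$ there is a filter of type $(16a\to a;a,a)$.*

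*Proof.* Let $\mathbb F=\mathbb F_{2^a}$. Write the input as $e=(u,\xi_1,\dots,\xi_{15k})$ with $u\in\mathbb F^k$ and $\xi_j\in\mathbb F$. Write the seed as $(r_1,\dots,r_{15k})$ with $r_j\in\mathbb F^k$. Define
$$h_r(e)=u+\sum_j\xi_jr_j .$$
Classify the pairs $(r,e)$ with $e_i=1$ by two pieces of data:

- the last index $j$ with $\xi_j\ne0$ and the value of $\xi_j$, or the fact that all $\xi_j$ vanish;
- the position of the first nonzero bit of $h_r(e)$, or the fact that $h_r(e)=0$.

There are at most $15k2^a\cdot2ka\le8^a$ classes. For fixed $r$, each is given by at most $1+15ka+ka\le17ka$ equations. The classes with $h_r(e)\ne0$ are passing.

If $h_r(e)=0$, then some $\xi_j$ is nonzero, since otherwise $e=0$. We discard that empty class. In each remaining class, $j$ and the value of $\xi_j$ are fixed, and
$$r_j=\xi_j^{-1}\Big(u+\sum_{j'<j}\xi_{j'}r_{j'}\Big).$$
With $\xi_j^{-1}$ a constant, the right side is linear in $e$, and its coefficients do not involve $r_j$. So (F3) holds with the $ka$ bits of $r_j$ predicted. ∎

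### 2.2 Composition with Retries

**Lemma 2.4.** *For $j=1,\dots,L$, let $h^j$ be a filter of type $(n_{j-1}\to n_j;\lambda_j,\mu_j)$ with $\mu_j\ge\theta\lambda_j$. Let $\lambda\ge\Lambda:=\sum_j\lambda_j$ be an integer. Let $R$ be the number of tuples of positive integers $(q_1,\dots,q_L)$ with $\sum_jq_j\lambda_j\le\lambda$. Then there is a filter of type*
$$\Big(n_0\to Rn_L;\ \lambda,\ \max\big\{\theta(\lambda-\Lambda),\ \min_j\mu_j\big\}\Big).$$

*Proof.* View the seed as a tape of $\lambda$ *segments*, each of $15k^2$ bits. For a tuple $q$ as in the statement, let $r^{q,j}$ be the $\lambda_j$ consecutive segments ending at position $\sum_{j'\le j}q_{j'}\lambda_{j'}$. Define $h_r(e)$ to be the concatenation, over all $R$ tuples, of
$$h^L_{r^{q,L}}\circ\dots\circ h^1_{r^{q,1}}(e).\tag{1}$$
The cells are defined by the following procedure, which maintains the invariant $e'_{i'}=1$.

> **Algorithm 1: Trace$(r,e,i)$**
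>
> 1. Set $e'\leftarrow e$, $i'\leftarrow i$ and $j\leftarrow1$.
> 2. If $j=L+1$, stop and *pass*. Otherwise, if fewer than $\lambda_j$ segments are unread, stop and *fail*.
> 3. Make an *attempt*: read the next $\lambda_j$ segments $\rho$, and record the cell of $h^j$ for coordinate $i'$ that contains $(\rho,e')$.
> 4. If that cell is passing, set $e'\leftarrow h^j_\rho(e')$, let $i'$ be the coordinate it names, and increase $j$ by one.
> 5. Go to Step 2.

Two pairs $(r,e)$ lie in the same new cell if they produce the same sequence of recorded cells. We call this sequence the *transcript*. By induction on $\lambda'$, a run with $\lambda'$ unread segments has at most $8^{\lambda'}$ continuations. So there are at most $8^\lambda$ transcripts.

Fix a transcript. It determines which segments each attempt reads, and which attempts pass. At every attempt, $e'$ is therefore a linear function of $e$ whose coefficients depend only on the segments read by earlier *passing* attempts.

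For (F1), fix $r$. An attempt in stage $j$ imposes at most $17k\lambda_j$ affine equations on $e'$, and hence on $e$. Together these equations characterize the transcript. The attempts read disjoint segments, so there are at most $17k\lambda$ equations.

For (F2), suppose the run passes after $q_j$ attempts in each stage $j$. The final $e'$ is then the block (1) indexed by $q$, and its coordinate $i'$ equals $1$. The transcript determines both $q$ and $i'$.

For (F3), suppose the run fails in stage $j$. It has read more than $\lambda-\lambda_j$ segments, of which $\sum_{j'<j}\lambda_{j'}$ belong to passing attempts. So the failing attempts have read more than $\lambda-\Lambda$ segments. In particular, there is at least one failing attempt. Let $P$ be the union of their predicted sets. These sets are disjoint, so $P$ has the required size.

Each bit in $P$ is a linear function of the current $e'$, with coefficients depending on the unpredicted bits of its own attempt. In turn, $e'$ is a linear function of $e$, with coefficients depending on passing attempts. None of the bits that determine these coefficients lies in $P$. This proves (F3). ∎

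### 2.3 Reducing the Output Length

We measure lengths as multiples of the cost. The first lemma sharply reduces this ratio, with yield a quarter of the cost.

**Lemma 2.5.** *Let $u\ge4$ be an integer, and let $\lambda\ge2^{u+3}a_0$ be a power of two. There is a filter of type $(2^{2^u}\lambda\to2^{u^2}\lambda;\ \lambda,\ \lambda/4)$.*

*Proof.* Let $a=\lambda/2^{u+3}$. For any $L\ge1$, blockwise use of Lemma 2.3 gives a chain of $L$ filters from length $16^La$ to length $a$, each with cost and yield $a$. Apply Lemma 2.4 with total cost $2La$. Here $R=\binom{2L}{L}\le4^L$, so we obtain type
$$(16^La\to4^La;\ 2La,\ La).\tag{2}$$

Since $4^L=16^{L/2}$, the filters (2) for $L=2^u,2^{u-1},\dots,1$ form a chain. Its input length is $16^{2^u}a\ge2^{2^u}\lambda$, and its output length is $4a$. Its costs sum to less than $\lambda/2$.

Apply Lemma 2.4 to this chain with $\theta=1/2$ and total cost $\lambda$. The yield is at least $\lambda/4$, and
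$$R\le\prod_{i=0}^u\frac{\lambda}{2^{i+1}a}=2^{(u+1)(u+4)/2}.$$
The output length is $4aR\le2^{(u+1)(u+2)/2}\lambda\le2^{u^2}\lambda$. ∎

Reaching a constant ratio takes an unbounded number of applications of Lemma 2.5. Composing them directly would make the yield a vanishing fraction of the cost. We nest them instead.

**Lemma 2.6.** *Let $U\ge7$ be an integer, and let $\lambda\ge2^{U^2}a_0$ be a power of two. There is a filter of type $(2^{2^{U-1}}\lambda\to2^{64}\lambda;\ \lambda,\ \lambda/5)$.*

*Proof.* Let $n=2^{2^{U-1}}\lambda$. Set $\lambda_6=\lambda$, and $\lambda_u=\lambda_{u-1}/2^u$ for $7\le u\le U$. Since $(7+\dots+U)+U+3\le U^2$, we have $\lambda_u\ge2^{u+3}a_0$ for each $u$. Set $\theta_U=1/4$ and $\theta_{u-1}=(1-2^{1-u})\theta_u$.

By downward induction on $u=U,\dots,6$, we construct a filter $H_u$ of type
$$(n\to2^{2^u}\lambda_u;\ \lambda_u,\ \theta_u\lambda_u).$$
We have $\lambda/\lambda_U\le2^{U^2}\le2^{2^{U-1}}$, so $n\le2^{2^U}\lambda_U$. Thus $H_U$ can be the identity map, with one passing cell for each coordinate.

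For $u\ge7$, consider the chain consisting of $H_u$ followed by the filter of Lemma 2.5 with parameters $u$ and $\lambda_u$. Apply Lemma 2.4 with $\theta=\theta_u$ and total cost $\lambda_{u-1}=2^u\lambda_u$. The yield is at least
$$\theta_u(\lambda_{u-1}-2\lambda_u)=\theta_{u-1}\lambda_{u-1}.$$
Since $R\le4^u$, the output length is at most
$$4^u2^{u^2}\lambda_u=2^{u^2+u}\lambda_{u-1}\le2^{2^{u-1}}\lambda_{u-1},$$
where we used $u\ge7$. This gives $H_{u-1}$.

Finally, $\theta_6\ge\frac14\big(1-\sum_{u\ge7}2^{1-u}\big)>\frac15$, so $H_6$ has the required type. ∎

### 2.4 Proof of Theorem 2.1

Define $u$ by $\lambda=2^{u+3}a_0$, and let $U=\lceil2\log u\rceil+1$. Then $2^{U-1}\ge u^2$. For large $\lambda$, we also have $U\ge7$ and $U^2\le u$. We chain the following $18$ filters, each of cost $\lambda$ and yield at least $\lambda/5$:

- Lemma 2.5, from length $2^{2^u}\lambda$ to $2^{u^2}\lambda$;
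- Lemma 2.6, from length $2^{u^2}\lambda$ to $2^{64}\lambda$;
- sixteen blockwise uses of Lemma 2.3 with $a=\lambda$, from length $2^{64}\lambda$ to $\lambda$.

Lemma 2.4 with total cost $\Lambda=18\lambda$ has $R=1$, and gives the claimed type.

It remains to compute the filter. We store every filter as tables listing all the matrices, equations and labels of Definition 2.2, for every seed. All filters above have cost at most $18\lambda$ and lengths $2^{O(\lambda)}$. Their tables therefore have size $2^{O(k^2\lambda)}$.

The fields in Lemma 2.3 have at most $2^\lambda$ elements and can be found by parallel exhaustive search. In Lemma 2.4, tuples and transcripts have descriptions of $O(\lambda)$ bits. We process all coordinates, seeds, tuples and transcripts in parallel. Each needs $O(\lambda)$ table lookups and matrix products. The construction uses these two lemmas $\mathrm{poly}(\lambda)$ times, which gives the stated work and depth. ∎

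## 3 From Circuits to Linear Systems

In this section we prove Theorem 1.6. A real function on $\mathbb F_2^s$ is represented by the list of its nonzero coefficients in the basis of characters $y\mapsto(-1)^{\alpha\cdot y}$.

### 3.1 Flat Combinations of Test Functions

**Lemma 3.1.** *For every rational $\eta\in(0,1]$ there is an integer $C$ such that the following holds for all $s\ge3$ and $N\ge s^C$. With work $N^{O(1/\eta)}$ and depth $\mathrm{polylog}(N)$, we can compute a positive integer $Q\le N^\eta$ and functions $M,f_1,\dots,f_{m_0}:\mathbb F_2^s\to\mathbb Q$, where $M(0)=1$ and $m_0\le N^{O(1/\eta)}$, such that:*

1. *For every $y$, the vector $(f_j(y))_j$ has at most $m_0/N$ nonzero entries, and $\sum_jf_j(y)^2\le m_0$.*
2. *For every $z\in\mathbb F_2^s$ and coordinate $i$, there are coefficients with $|x_j|\le Q/m_0$ such that*
$$[y_i\ne z_i]\,M(y+z)=\sum_jx_jf_j(y)\qquad\text{for all }y.$$

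*Proof.* Let $k=5\lceil110/\eta\rceil$. Let $\lambda$ be the least power of two for which $v:=k\lambda/5$ is at least $\log N$. If $C$ is large enough, then Theorem 2.1 applies, $s\le2^{\lambda/(8a_0)}$, and $N\le2^v\le N^2$. Restrict the filter of that theorem to inputs supported on the first $s$ coordinates. Set
$$M(e)=\Pr_r[h_r(e)=0],\qquad Q=2^{55\lambda}=2^{275v/k}\le N^\eta .$$

*The functions.* There are at most $s\cdot8^{18\lambda}\le Q$ pairs consisting of a coordinate and one of its failing cells. We define a block of functions for each pair. All blocks have the same size, and we add blocks of zero functions to make exactly $Q$ blocks.

Fix a failing cell $\mathcal C$. Choose exactly $v$ of its predicted positions. Write $r=(\rho,\omega)$, where $\omega\in\mathbb F_2^v$ consists of the chosen bits. By (F3), there are matrices $W_\rho$ with
$$\omega=W_\rho e\qquad\text{whenever }(r,e)\in\mathcal C.\tag{3}$$
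Let $D=17k\cdot18\lambda+k\lambda$. By (F1), for every $r$ there are $B_r\in\mathbb F_2^{D\times s}$ and $c_r\in\mathbb F_2^D$ such that
$$(r,e)\in\mathcal C\ \text{ and }\ h_r(e)=0\quad\Longleftrightarrow\quad B_re=c_r .$$
The block of $\mathcal C$ consists of the functions
$$f_{\rho,\alpha,w,\beta}(y)=[W_\rho y=w]\sum_{\omega\in\mathbb F_2^v}(-1)^{\beta\cdot\omega+\alpha\cdot B_{(\rho,\omega)}y},$$
for all $\rho$, all $\alpha\in\mathbb F_2^D$ and all $w,\beta\in\mathbb F_2^v$.

The total number of functions is $m_0=2^{O(k^2\lambda)}=N^{O(1/\eta)}$. The indicator of $j$ affine equations is an average of $2^j$ signed characters. Hence the Fourier expansions of $M$ and of these functions can be computed within the stated bounds.

*Property 1.* Fix $y,\rho,\alpha$. Only $w=W_\rho y$ gives nonzero values, so at most a $2^{-v}\le1/N$ fraction of the entries are nonzero. By Parseval's identity in $\beta$,
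$$\sum_{w,\beta}f_{\rho,\alpha,w,\beta}(y)^2=2^{2v}.$$
This equals the number of pairs $(w,\beta)$, as required.

*Property 2.* Fix $z$ and $r=(\rho,\omega)$. Put $w=\omega+W_\rho z$. By (3), the equation $B_r(y+z)=c_r$ implies $W_\rho y=w$. Therefore
$$
\begin{aligned}
[B_r(y+z)=c_r]&=[W_\rho y=w]\ \mathbb E_\alpha(-1)^{\alpha\cdot(B_ry+B_rz+c_r)}\\
&=\mathbb E_{\alpha,\beta}\,(-1)^{\alpha\cdot(B_rz+c_r)+\beta\cdot\omega}\,f_{\rho,\alpha,w,\beta}(y),
\end{aligned}
$$
where the second line is Fourier inversion in $\beta$.

Now average over $r$. For fixed $\rho$, the map $\omega\mapsto w$ is a bijection. So each of the $m_0/Q$ functions in the block occurs exactly once, with a coefficient $\pm Q/m_0$ that does not depend on $y$.

By (F2), $h_r(e)\neq0$ on passing cells. Hence
$$[e_i=1]\,M(e)=\sum_{\mathcal C\text{ failing for }i}\Pr_r\big[(r,e)\in\mathcal C,\ h_r(e)=0\big].$$
Take $e=y+z$. Different cells use different blocks, so Property 2 follows. ∎

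### 3.2 Proof of Theorem 1.6

Let $\pi_t$ be the permutation of $\mathbb F_2^s$ computed by gate $t$, and let $J_t$ be its three wires. Let $z_0$ be the input, and let $z_t=\pi_t(z_{t-1})$. Take $Q,M,f_j$ from Lemma 3.1, and write $M_t(y)=M(y+z_t)$. The reduction uses only $M_0$. The other $M_t$ appear only in the analysis.

Let $\mathcal X$ be the set of characters in the expansion of $M$. Every $M_t$ lies in the span of $\mathcal X$.

**The System.** We work with tuples $(g_0,\dots,g_T)$ of functions on $\mathbb F_2^s$. Write $g^{(t)}$ for the tuple with $g$ in position $t$ and zero elsewhere. Let $\mathcal Z$ be the span of the tuples

- **(Z1)** $(g\circ\pi_t)^{(t-1)}-g^{(t)}$, where $g=[y_{J_t}=a]\chi$, $1\le t\le T$, $a\in\mathbb F_2^3$ and $\chi\in\mathcal X$;
- **(Z2)** $([y_1=0]\chi)^{(T)}$, where $\chi\in\mathcal X$.

Next we define $16T+1$ *groups*, each of $m_0$ tuples. For each gate $t$ and each $a\in\mathbb F_2^3$, there are two groups,
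$$\big\{([y_{J_t}=a]f_j)^{(t-1)}\big\}_j\qquad\text{and}\qquad\big\{([y_{J_t}=a]f_j)^{(t)}\big\}_j .$$
The last group is $\{f_j^{(T)}\}_j$. List all these tuples, with multiplicity, as $\Phi_1,\dots,\Phi_m$, where $m=(16T+1)m_0$. Our system is
$$\sum_{\ell=1}^m x_\ell\Phi_\ell-\frac{m_0}{Q}M_0^{(0)}\in\mathcal Z.\tag{4}$$

In (Z1), the function $g\circ\pi_t$ equals $\pm[y_{J_t}=a']\chi$, where the gate maps $a'$ to $a$. So every tuple above has an explicit Fourier expansion of polynomial size. Writing (4) in Fourier coordinates and projecting onto $\mathcal Z^\perp$ gives a rational system $Ax=b$. This is linear algebra, which is in NC [Csa76, Mul87]. Only $b$ depends on $z_0$.

**The Circuit Outputs 1.** Consider the linear functional
$$\mathrm{ev}(g_0,\dots,g_T)=\sum_tg_t(z_t).$$
It vanishes on (Z1). It vanishes on (Z2) because $(z_T)_1=1$. Also, $\mathrm{ev}(M_0^{(0)})=M(0)=1$.

Let $u_\ell=\mathrm{ev}(\Phi_\ell)$, and let $S$ be the support of $u$. Applying Property 1 to each group gives $|S|\le m/N$ and $\|u\|_2^2\le m$. Every solution of (4) satisfies $\langle x,u\rangle=m_0/Q$. Therefore
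$$\|x_S\|_2\ge\frac{m_0}{Q\sqrt m}=\frac{\sqrt m}{(16T+1)Q}\ge\frac{\sqrt m}{\Gamma}.$$

**The Circuit Outputs 0.** We start from the identity
$$M_0^{(0)}=\sum_{t=1}^T\big(M_{t-1}^{(t-1)}-M_t^{(t)}\big)+M_T^{(T)}.\tag{5}$$
Fix $t$, and write $J=J_t$, $a^-=(z_{t-1})_J$ and $a^+=(z_t)_J$. By reversibility, $\pi_t(y)_J=a^+$ if and only if $y_J=a^-$. In that case, $\pi_t(y)+z_t=y+z_{t-1}$. Hence
$$\big([y_J=a^+]M_t\big)\circ\pi_t=[y_J=a^-]M_{t-1}.$$
By (Z1), it follows that modulo $\mathcal Z$,
$$M_{t-1}^{(t-1)}-M_t^{(t)}\equiv\sum_{a\ne a^-}\big([y_J=a]M_{t-1}\big)^{(t-1)}-\sum_{a\ne a^+}\big([y_J=a]M_t\big)^{(t)}.$$

In each term on the right, $a$ disagrees with the true state at that time in some coordinate $i\in J$. Take the identity of Property 2 for that state and coordinate, and multiply it by $[y_J=a]$. This expresses the term through its own group, with coefficients at most $Q/m_0$ in absolute value.

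By (Z2), $M_T^{(T)}\equiv([y_1=1]M_T)^{(T)}$. Since $(z_T)_1=0$, Property 2 expresses this through the last group, with the same bound on the coefficients.

No group is used twice. Substituting into (5) and multiplying by $m_0/Q$ gives a solution of (4) with $\|x\|_\infty\le1$. ∎

## 4 Hardness of Regression

### 4.1 Preliminaries

**The Source Problem.** Evaluating a circuit of NAND gates is P-complete [GHR95]. Give each gate a fresh wire, initialized to $1$, and add the product of the gate's inputs to that wire modulo $2$. This turns a circuit of size $n$ into a reversible circuit with $s,T=O(n)$.

In this section, $1/\eta$ is an integer, and we apply Theorem 1.6 with
$$N=\max\{s^C,(17T)^{1/\eta}\}.\tag{6}$$
Then $N=\mathrm{poly}(n)$ and $\Gamma\le N^{2\eta}$, and there are $N^{O(1/\eta)}$ variables. By padding the circuit, we may assume that $N$ is large.

If the system has no solution, the circuit outputs $1$. If $b=0$, it outputs $0$. Both cases can be detected in NC, and the reduction then returns a trivial instance. So we may assume that the solution set $\mathcal A$ is nonempty and does not contain $0$.

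**Duality.** Let
$$\mathcal A^\circ=\{y:\langle x,y\rangle=1\text{ for all }x\in\mathcal A\}.$$
This is an affine subspace, and equations for it can be computed in NC. For any norm with dual norm $\|\cdot\|_*$, the Hahn–Banach theorem gives
$$\min_{x\in\mathcal A}\|x\|\cdot\min_{y\in\mathcal A^\circ}\|y\|_*=1.\tag{7}$$
Thus a gap for one norm gives the same gap for its dual, with the two cases exchanged.

**Rounding.** In NC, we can delete dependent equations and orthogonalize the rest. We then scale by powers of two so that $b$ and every row of $A$ have Euclidean norm in $[1,2]$. This multiplies OPT by a known number. Now round every entry to within $m^{-5}$. The new matrix has $O(\log m)$-bit entries and condition number at most $3$.

Any solution $x$ of either system has $\|x\|_2\ge1/3$. Its residual in the other system is therefore $O(m^{-4})\|x\|_2$, and so is its Euclidean distance from a solution of that system. All our norms lie between $\ell_\infty$ and $\ell_1$. So rounding changes OPT by a factor $1+O(m^{-3})$.

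### 4.2 Proof of Theorem 1.1

The problem is in P by standard convex optimization [NN94]. For hardness, conjugate exponents have the same $\varepsilon$, so by (7) we may assume $p>2$. Take $\eta=1/\lceil4/\varepsilon\rceil$, so that $\Gamma\le N^{\varepsilon/2}$.

If the circuit outputs $0$, then $\mathrm{OPT}\le m^{1/p}$. If it outputs $1$, Hölder's inequality shows that every solution satisfies
$$\|x\|_p\ge|S|^{-\varepsilon}\|x_S\|_2\ge\Big(\frac Nm\Big)^{\varepsilon}\frac{\sqrt m}{\Gamma}\ge N^{\varepsilon/2}m^{1/p}.$$
Since $m\le N^{O(1/\varepsilon)}$, the gap is $m^{\Omega(\varepsilon^2)}$. This is a fixed power of $m$, so a fixed rational approximation to $1/p$ suffices to compute a threshold. Rounding as in Section 4.1 gives the bounds on the entries and the condition number. ∎

Corollary 1.2 follows because $m=\mathrm{poly}(n)$, and NC reductions run in polylogarithmic depth and space.

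### 4.3 Proof of Theorem 1.3

For the given norm on $\mathbb R^m$, define
$$\varphi(j)=\|e_1+\dots+e_j\|,\qquad\psi(j)=\frac{\varphi(j)}{\sqrt j},\qquad g(j)=\min_{i\le j}\psi(i),\qquad H=\sum_{i\le m}\frac1i .$$
Symmetric norms are monotone in the absolute values of the coordinates. So $g(j)\ge j^{-1/2}$, and the $i$-th largest absolute entry of $x$ is at most $\|x\|/\varphi(i)$. Summing squares gives
$$\|x\|\ge\frac{g(j)}{\sqrt H}\,\|x_S\|_2\qquad\text{whenever }|S|\le j.\tag{8}$$

We first find a scale at which the norm is far from Euclidean. The dual norm is also symmetric, and averaging over permutations shows that $\varphi_*(j)=j/\varphi(j)$. Applying (8) with $j=m$ to both norms gives
$$\Delta\le \frac{H}{g(m)\,g_*(m)}.$$
So for large $m$, one of $g(m)$ and $g_*(m)$ is at most $m^{-\varepsilon/3}$. By (7), we may assume it is $g(m)$.

Take $\eta=1/\lceil24/\varepsilon\rceil$, so that $\Gamma\le N^{\varepsilon/12}$. The system of Theorem 1.6 has $m_1\le N^{E_0}$ variables, for an integer $E_0=O(1/\varepsilon)$. We use the norm in dimension $m=N^E$, where $E=\lceil3E_0/\varepsilon\rceil$. Then $g(N^{E_0})\ge m^{-\varepsilon/6}$, and so
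$$g(N^{E_0})/g(N^E)\ge N^{E\varepsilon/6}.$$
Some integer $h\in[E_0,E)$ must have $g(N^h)/g(N^{h+1})\ge N^{\varepsilon/6}$. The minimum defining $g(N^{h+1})$ is then attained at some $K\in(N^h,N^{h+1}]$. For this $K$,
$$m_1\le K\le m\qquad\text{and}\qquad g(\lfloor K/N\rfloor)\ge N^{\varepsilon/6}\psi(K).\tag{9}$$
By trying every $K$ for both the norm and its dual, we can find in NC a choice that satisfies (9) up to a constant factor.

We now place the instance at this scale. Repeat each of its coordinates $\lfloor K/m_1\rfloor$ times, and append zeros to reach dimension $m$. The solutions form an affine subspace of $\mathbb R^m$, with between $K/2$ and $K$ repeated coordinates.

If the circuit outputs $0$, then $\mathrm{OPT}\le\varphi(K)=\psi(K)\sqrt K$. If it outputs $1$, every solution has Euclidean norm at least $\sqrt{K/2}/\Gamma$ on a set of at most $\lfloor K/N\rfloor$ coordinates. By (8) and (9), the gap is
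$$\Omega\Big(\frac{N^{\varepsilon/6}}{\Gamma\sqrt H}\Big)\geq\Omega\Big(\frac{N^{\varepsilon/12}}{\sqrt{\log m}}\Big).$$
Since $E=O(1/\varepsilon^2)$, this is $m^{\Omega(\varepsilon^3)}$. ∎

## 5 Optimality of Acceleration

The loss $\Gamma$ in Theorem 1.6 is nearly linear in $T$ when the circuit has few wires. This is what makes the exponent of $\kappa$ tight.

### 5.1 Proof of Theorem 1.5

*Part 1.* We may assume that $\gamma\le1/2$ is rational. Apply Theorem 1.6 with $\eta=\gamma/6$ and $N=T^3$. This is allowed whenever $s\le T^{3/C}$. We get $m=\mathrm{poly}(T)$ and $\Gamma=17\,T^{1+\gamma/2}$. For large $T$, we have $\sqrt N\ge2\Gamma$. Choose an integer $\kappa=\Theta(\Gamma^2)$ with $\kappa\ge12\Gamma^2+1$.

If the circuit outputs $0$, the flat solution has $F_\kappa(x)\le m$. If it outputs $1$, every solution satisfies
$$\big\|(|x|-1)_+\big\|_2\ge\|x_S\|_2-\sqrt{|S|}\ge\frac{\sqrt m}{\Gamma}-\sqrt{\frac mN}\ge\frac{\sqrt m}{2\Gamma}.$$
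It follows that $F_\kappa(x)\ge(\kappa-1)m/(4\Gamma^2)\ge3m$.

An approximation within a factor $2$ therefore determines the output. An algorithm of depth $\kappa^{1/2-\gamma}m^{o(1)}$ would evaluate the circuit in depth
$$T^{(1+\gamma/2)(1-2\gamma)+o(1)}\le T^{1-\gamma}.$$
This contradicts Hypothesis 1.4.

*Part 2.* Apply the reduction of Section 4.2 directly to reversible circuits with $s\le T^{1/C}$. In (6), we then have $N=(17T)^{1/\eta}$. So $m\le T^{O(1/\varepsilon^2)}$, with an absolute constant in the exponent. For small enough $c$, depth $m^{c\varepsilon^2}$ is at most $\sqrt T$. This again contradicts Hypothesis 1.4. ∎
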